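\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\Oi}{\Omega^{\infty}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\SD}{\mathrm{SP}_{\Delta}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
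\DeclareMathOperator{\rank}{rank}

\title{The Goodwillie Tower of the Zero-Sphere\\ and the Mod 2 Whitehead Complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We answer a question of Dwyer: the connecting maps of the $2$-adic Goodwillie tower of the identity, evaluated at $S^0$, form a contracting homotopy for the mod $2$ Whitehead complex. The proof uses a multiplication on $P_n(S^0)$ for which every point coming from $P_{2n}(S^0)$ is idempotent. A Blakers--Massey theorem for functors turns this into stable maps between consecutive layers, and we identify these maps modulo $2$ with the Whitehead differentials. As an application we determine all the Goodwillie approximations of $S^0$ at every prime.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The Goodwillie tower of the identity \cite{G03} resolves a pointed space by infinite loop spaces. At the prime $2$, the nontrivial layers for the space $S^0$ are
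\[ D_{2^k}(S^0)\simeq \Omega^k\Oi M(k), \qquad k\ge 0, \]
where $M(k)$ is the Steinberg summand of $\Sigma^\infty_+B(\Z/2)^k$. Consecutive layers are joined by \emph{connecting maps}
\[ s_k:\Omega^k\Oi M(k)\to\Omega^k\Oi M(k+1). \]
The same spectra occur in the symmetric power filtration of $H\Z/2$. There they are joined by stable maps in the opposite direction, which form the \emph{mod $2$ Whitehead complex}
\[ \cdots\to M(2)\xrightarrow{d_1}M(1)\xrightarrow{d_0}M(0)\xrightarrow{d_{-1}}H\Z/2 . \]
Dwyer asked whether the tower provides a contracting homotopy for this complex. The question is recorded by Arone and Lesh in the discussion following \cite[Conjecture 2.28]{AL10}. Our main result says that it does. In the statement, the tower and the spectra are completed at $2$, and $s_{-1}=0$.
\vspace*{2mm}

\noindent
{\bf Theorem~\ref{thm:dwyer}}
\begin{enumerate}
\item[(1)] For all $i\ge1$ and $k\ge0$, the endomorphism $d_ks_k+s_{k-1}d_{k-1}$ of $\pi_iM(k)$ is an automorphism.
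\item[(2)] Let $\psi_k:\Oi M(k)\to\Oi M(k+1)$ be any $k$-fold deloopings of the maps $s_k$, and let $\psi_{-1}:\Z/2=S^0\to\Oi M(0)$ be the unit. Then $d_k\psi_k+\psi_{k-1}d_{k-1}$ is a self-equivalence of $\Oi M(k)$ for all $k\ge0$.
\end{enumerate}
\vspace*{1mm}

Our second result describes the stages of the tower. We write $\SD(k)$ for the $k$-th stage of the filtration of $H\Z/2$.
\vspace*{2mm}

\noindent
{\bf Theorems~\ref{thm:stages-two} and~\ref{thm:stages-odd}}
In the $2$-adic tower, for $k\ge1$ and $2^k\le n<2^{k+1}$, we have
\[ P_n(S^0)\simeq S^0\times\Omega^{2k}\Oi\SD(k). \]
In the $p$-adic tower for an odd prime $p$, we have
\[ P_n(S^0)\simeq\begin{cases} S^0\times D_{p^k}(S^0) & \text{if } p^k\le n<2p^k,\ k\ge1,\\ S^0 & \text{if } 2p^k\le n<p^{k+1},\ k\ge 0.\end{cases} \]
\vspace*{1mm}

The exactness of the Whitehead complexes on homotopy groups at the prime $2$ is a theorem of Kuhn \cite{K82}, which extends the Kahn--Priddy theorem \cite{KP72}. The link with Goodwillie calculus comes from the computation of the layers by Arone--Mahowald \cite{AM99} and Arone--Dwyer \cite{AD01}. Deloopings of the connecting maps for spheres were constructed by Arone, Dwyer and Lesh \cite{ADL08}. Part (1) of our theorem does not involve deloopings, and part (2) holds whichever ones are chosen.

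The closest earlier result is the theorem of Behrens \cite{B11} and Kuhn \cite{K15} that the tower of $S^1$ contracts the Whitehead complex of $H\Z_{(p)}$. Nervo \cite{N26} recently gave an abelian model for the approximations of $S^1$. He raised the corresponding problem for $S^0$, observed that it is essentially equivalent to Dwyer's question, and proved that the tower of $S^0$ converges at the prime $2$. The proofs of Behrens and Kuhn go through the homology of infinite loop spaces. We need no such calculation, and we use neither their theorem nor \cite{K82}.

We work in $\infty$-categories, so limits, colimits and spaces of natural transformations are understood in the homotopy invariant sense.

Our main tool is a pairing $P_n(X)\wedge P_n(Y)\to P_n(X\wedge Y)$. It gives a squaring map $P_n(X)\to P_n(X\wedge X)$, which can be compared with the map induced by the diagonal $\Delta:X\to X\wedge X$. The two agree on $X$, and their target is $2n$-excisive, so they agree on $P_{2n}(X)$. For $X=S^0$ this is the equation $x=x^2$. At the first stage the argument is a relative of Segal's proof of the Kahn--Priddy theorem \cite{S74}. At the higher stages it gives the following.
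\vspace*{2mm}

\noindent
{\bf Theorem~\ref{thm:null}}
For $n\ge2$ the natural transformation
\[ \fib\big(P_{2n}(X)\to P_{n-1}(X)\big)\to P_n(X)\xrightarrow{P_n(\Delta)}P_n(X\wedge X) \]
is null.
\vspace*{2mm}

For a finite set $X$ it follows that $P_{2n}(X)\to P_n(X)$ factors through $X$, without any localization (Proposition~\ref{prop:finite-set}). To obtain stable maps, we apply the dual Blakers--Massey theorem of Anel, Biedermann, Finster and Joyal \cite{ABFJ18} to the null-homotopy above (Proposition~\ref{prop:delta}). This produces maps $\delta_k:M(k+1)\to M(k)$ which the $s_k$ contract. In Proposition~\ref{prop:comparison} we show that $\delta_k\equiv d_k$ modulo $2$, and the main theorem follows. The comparison uses the groups of stable maps between Steinberg summands, whose computation is recalled in Appendix~\ref{sec:appendix}.

\section{Prerequisites}

In this section we fix the towers under study and state the results that we take from the literature.

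\subsection{The integral and the $p$-adic tower}\label{subsec:towers}

Functors are defined on finite pointed spaces, take values in pointed spaces or spectra, and send a point to a point. We use two facts from \cite{G03}. First, for a space-valued functor $F$ the map $P_nF\to P_{n-1}F$ is the fiber of a natural map from $P_{n-1}F$ to an $n$-homogeneous functor. Second, the assignment
\[ C\mapsto\big(X\mapsto\Oi(C\wedge X^{\wedge n})_{h\Sigma_n}\big) \]
is an equivalence from spectra with $\Sigma_n$-action to $n$-homogeneous space-valued functors.

Let $I$ be the inclusion functor $I(X)=X$. We treat two cases together. In the \emph{integral case} we put $P_n=P_nI$. In the \emph{$p$-adic case} we put $P_n=P_n\hat I$, where $\hat I(X)$ is the Bousfield--Kan $p$-completion of $X$ \cite{BK72}. The word \emph{complete} means $p$-complete in the second case and imposes no condition in the first. We write $\bS$ for the complete sphere spectrum.

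In both cases there are natural maps $\eta:I\to P_n$ and fiber sequences
\begin{equation}\label{eq:principal}
D_n\xrightarrow{\ \iota\ }P_n\longrightarrow P_{n-1}\xrightarrow{\ \kappa\ }BD_n ,
\end{equation}
where $D_n=\Oi\bD_n$, $BD_n=\Oi\Sigma\bD_n$, and $\bD_n(X)=(\partial_n\wedge X^{\wedge n})_{h\Sigma_n}$. The $p$-adic derivative $\partial_n$ is the completion of the integral one, which is a finite spectrum. In particular $\bD_n(X)$ is complete.

The space $P_nF(X)$ is a sequential colimit of finite limits of the values of $F$ on joins $X\star U_1\star\dots\star U_r$, with $U_j$ nonempty finite sets. One may take $r\ge2$, so that these joins are simply connected. The construction does not use base points. Hence the spaces $P_n(X)$, the maps between them and the maps $\eta$ are natural for unpointed maps of $X$.

\begin{definition}
Let $\cE_n$ be the smallest class of space-valued functors which is closed under limits and contains $\Oi\bH$ for every $n$-excisive functor $\bH$ with values in complete spectra. We put
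\[ G_n(X)=P_n(X\wedge X). \]
\end{definition}

Every member of $\cE_n$ is $n$-excisive. The functor $\bD_j(X\wedge-)$ is $j$-excisive for each $X$, and $X\mapsto\bD_j(X\wedge X)$ is $2j$-homogeneous. By induction along~\eqref{eq:principal} we find
\begin{equation}\label{eq:membership}
P_n(X\wedge-)\in\cE_n\qquad\text{and}\qquad G_n\in\cE_{2n}.
\end{equation}

\begin{lemma}\label{lem:universal}
For $H\in\cE_n$, the restriction map $\eta^*:\Nat(P_n,H)\to\Nat(I,H)$ is an equivalence.
\end{lemma}

\begin{proof}
In the integral case this is the universal property of $P_n$. In the $p$-adic case we may assume that $H=\Oi\bH$, and we must show that
\[ \Nat(\Sigma^\infty\hat I,\bH)\to\Nat(\Sigma^\infty I,\bH) \]
is an equivalence. Let $K$ be the cofiber of $\Sigma^\infty I\to\Sigma^\infty\hat I$. Multiplication by $p$ is invertible on $K(X)$ for simply connected $X$, hence on $P_nK(X)$ for all $X$. Since $\bH$ is $n$-excisive and has complete values, the space $\Nat(K,\Sigma^j\bH)\simeq\Nat(P_nK,\Sigma^j\bH)$ is contractible for all $j$.
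\end{proof}

\subsection{The dual Blakers--Massey theorem}

A natural transformation is a \emph{$P_m$-equivalence} if it induces an equivalence on $m$-excisive approximations.

\begin{theorem}[{\cite[Theorem 3.4.2]{ABFJ18}}]\label{thm:dual-bm}
Suppose that
\[
\begin{tikzcd}
V \ar[r] \ar[d] & W \ar[d, "f"] \\
W' \ar[r, "g"'] & B
\end{tikzcd}
\]
is a cartesian square of space-valued functors, with $f$ a $P_a$-equivalence and $g$ a $P_b$-equivalence. Then $W\sqcup_VW'\to B$ is a $P_{a+b+1}$-equivalence.
\end{theorem}

\begin{cor}\label{cor:factor}
Let $n\ge1$ and let $V\to W\to B$ be a fiber sequence of functors with $P_{n-1}W\simeq *$ and $P_{2n-1}B\simeq *$. Let $G$ be $2n$-excisive. Then every map $W\to G$ which is null on $V$ factors through $B$.
\end{cor}

\begin{proof}
Take $W'=*$, $a=n-1$ and $b=2n-1$. The map from the cofiber of $V\to W$ to $B$ is a $P_{3n-1}$-equivalence, and $3n-1\ge2n$.
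\end{proof}

\subsection{The mod 2 Whitehead complex}\label{subsec:whitehead}

In this subsection spectra are completed at $2$. Cohomology is always taken with coefficients in $\F_2$. Put $\SD(0)=L(0)=M(0)=\bS$ and $L(-1)=0$. For $k\ge1$ let $\SD(k)$ be the cofiber of the doubling map of symmetric powers $\SP^{2^{k-1}}(\bS)\to\SP^{2^k}(\bS)$, and put
\[ M(k)=\Sigma^{-k}\SD(k)/\SD(k-1),\qquad L(k)=\Sigma^{-k}\SP^{2^k}(\bS)/\SP^{2^{k-1}}(\bS), \]
where the last quotient is by the standard inclusion. The differential $d_k:M(k+1)\to M(k)$ is the boundary map of the filtration $\SD$. We use the following results of Mitchell and Priddy \cite{MP83}, who write $D(k)$ for $\SD(k)$.

\begin{enumerate}
\item[(W1)] The colimit of the $\SD(k)$ is $H\Z/2$, and $H^*\SD(k)$ is the quotient of the Steenrod algebra by the span of the admissible monomials of length greater than $k$.
\item[(W2)] The spectrum $M(k)$ is the summand of $\Sigma^\infty_+B(\Z/2)^k$ defined by the Steinberg idempotent, and $M(k)\simeq L(k)\vee L(k-1)$. The cohomology of $\Sigma^kL(k)$ has as a basis the admissible monomials of length $k$ which do not end in $Sq^1$.
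\end{enumerate}

We fix such splittings. By (W1) each $d_k$ is zero in cohomology. By (W2) the spectrum $L(k)$ has a single bottom cell, in dimension
\[ e_k=2^{k+1}-2-k;\qquad e_0=0,\quad e_1=1,\quad e_2=4. \]
The groups $\pi_iM(k)$ are finite $2$-groups for $i\ge1$. Since $L(1)\simeq\Sigma^\infty\mathbb{R}P^\infty$, we have
\begin{equation}\label{eq:low}
\pi_1M(0)=\Z/2,\qquad\pi_1M(1)=(\Z/2)^2,\qquad\pi_1M(2)=\Z/2 .
\end{equation}
Apart from the last of these groups, $\pi_iM(k)=0$ whenever $k>i\ge1$.

The next statement is a known consequence of the Segal conjecture, see Nishida \cite{N87}. A proof is given in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:maps}
For $j,k\ge0$, the group $[L(j),L(k)]$ is a free $\Z_2$-module of rank one if $j=k$ or $j=k+1$, and is zero otherwise.
\end{proposition}

In particular the ring $[L(k),L(k)]$ is $\Z_2$. Choose generators $g_k$ of $[L(k+1),L(k)]$ for $k\ge0$. Then $g_{k-1}g_k=0$. A map $M(k+1)\to M(k)$ is determined by three components
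\begin{equation}\label{eq:coordinates}
L(k+1)\xrightarrow{a\,g_k}L(k),\qquad L(k)\xrightarrow{\ b\ }L(k),\qquad L(k)\xrightarrow{c\,g_{k-1}}L(k-1),
\end{equation}
with $a,b,c\in\Z_2$. We call $(a,b,c)$ its \emph{coordinates}. For $k=0$ there is no coordinate $c$.

\subsection{The layers at the zero-sphere}

The following facts about the $p$-adic tower are due to Arone--Mahowald \cite{AM99} and Arone--Dwyer \cite{AD01}. They are often stated for spheres of positive dimension. They pass to $S^0$ by the Thom isomorphism, which identifies the mod $p$ homology of $(C\wedge S^{mn})_{h\Sigma_n}$ with a shift of that of $C_{h\Sigma_n}$, naturally in $C$, whenever $m$ is even or $p=2$.

\begin{enumerate}
\item[(L1)] For $p=2$, the spectrum $\bD_n(S^0)$ is zero unless $n$ is a power of $2$, and $\bD_{2^k}(S^0)\simeq\Sigma^{-k}M(k)$.
\item[(L2)] For $p=2$ and $k\ge1$, the Euler class $e\in H^*(B\Sigma_{2^k})$ of the reduced permutation representation acts injectively on $H^*\bD_{2^k}(S^0)$.
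\item[(L3)] For $p$ odd, the spectrum $\bD_n(S^0)$ is zero unless $n=p^k$ or $n=2p^k$, and there is an equivalence $\Sigma\bD_{2p^k}(S^0)\simeq\bD_{p^k}(S^0)$.
\end{enumerate}

We fix equivalences as in (L1). Our results hold for every such choice.

Statement (L2) is the Thom isomorphism translation of the fact that the suspension map $\Sigma\bD_{2^k}(S^m)\to\bD_{2^k}(S^{m+1})$ is onto in homology, which one reads off the basis of \cite[Section 3]{AM99}. In the model of \cite{AD01}, the class $e$ acts on a summand of the polynomial ring $H^*B(\Z/2)^k$ as the product of the nonzero linear forms.

Statement (L3) comes from the James fibration $X\to\Omega\Sigma X\to\Omega\Sigma(X\wedge X)$ for an odd sphere $X$, see \cite[Section 4]{AM99}. For $n=p^k$ its two maps induce equivalences $\Sigma\bD_n(X)\to\bD_n(\Sigma X)$ and $\bD_{2n}(\Sigma X)\to\bD_n(\Sigma X\wedge X)$. These are induced by equivariant maps of derivatives, so by the Thom isomorphism they remain equivalences for the spectrum $X=S^{-1}$.

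\section{Idempotents in the Goodwillie Tower}

Until the end of Subsection~\ref{subsec:stable}, the tower may be integral or $p$-adic unless we say otherwise.

\subsection{The diagonal and the square}

Every functor $F$ has an assembly map $F(X)\wedge Y\to F(X\wedge Y)$, natural in $X$, $Y$ and $F$. For $F=I$ it is the identity.

\begin{construction}\label{cons:pairing}
Let $A$ be a functor, and let $H(X,Y)$ be a functor of two variables with $H(X,-)\in\cE_n$ for each $X$. By adjunction and Lemma~\ref{lem:universal}, every natural map $A(X)\wedge Y\to H(X,Y)$ has a unique extension to $A(X)\wedge P_n(Y)$. By~\eqref{eq:membership} this applies to the assembly map of $P_n$, and we obtain a pairing
\[ \mu:P_n(X)\wedge P_n(Y)\to P_n(X\wedge Y). \]
Writing $\Delta$ for the reduced diagonal of a pointed space, we define $\alpha,\beta:P_n\to G_n$ by
\[ \alpha_X=P_n(\Delta_X),\qquad\beta_X=\mu\circ\Delta_{P_n(X)} . \]
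\end{construction}

For $n=1$ we have $P_1(X)=\Oi(\bS\wedge X)$, and by uniqueness $\mu$ is the usual smash product pairing. In particular, on $P_1(S^0)=\Oi\bS$ we have $\alpha(x)=x$ and $\beta(x)=x^2$.

\begin{lemma}\label{lem:square}
Let $q:P_{2n}\to P_n$ be the projection.
\begin{enumerate}
\item[\emph{(1)}] For $n\ge1$, the natural transformations $\alpha q$ and $\beta q$ are homotopic.
\item[\emph{(2)}] For $n\ge2$, the natural transformation $\beta\iota:D_n\to G_n$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). By naturality of assembly, $\mu\circ(\eta_X\wedge\eta_Y)\simeq\eta_{X\wedge Y}$. So $\alpha q$ and $\beta q$ both restrict along $\eta:I\to P_{2n}$ to $\eta_{X\wedge X}\circ\Delta_X$. Since $G_n\in\cE_{2n}$, Lemma~\ref{lem:universal} applies.

(2). The map $\mu\circ(\iota\wedge\id)$ is the unique extension to $D_n(X)\wedge P_n(Y)$ of the composite
\[ D_n(X)\wedge Y\to\Oi(\bD_n(X)\wedge Y)\to D_n(X\wedge Y)\xrightarrow{\ \iota\ }P_n(X\wedge Y). \]
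As a functor of $Y$, the second term belongs to $\cE_1$. Hence the first arrow extends to $D_n(X)\wedge P_1(Y)$. By uniqueness, $\mu\circ(\iota\wedge\id)$ factors through the projection to $D_n(X)\wedge P_1(Y)$. For $n\ge2$ the map $D_n\to P_1$ is null, and therefore so is $\mu\circ(\iota\wedge\iota)$.
\end{proof}

\begin{theorem}\label{thm:null}
Let $V_n=\fib(P_{2n}\to P_{n-1})$. For $n\ge2$, the composite
\[ V_n\to P_n\xrightarrow{\ \alpha\ }G_n \]
is null. For $n=1$, the same holds with $\alpha$ replaced by $\alpha-\beta$.
\end{theorem}

\begin{proof}
The map $V_n\to P_n$ factors both through $P_{2n}$ and through $D_n$. Apply Lemma~\ref{lem:square}.
\end{proof}

\subsection{The tower of a finite set}

\begin{proposition}\label{prop:finite-set}
Let $X$ be a finite pointed set and $n\ge1$. There is a retraction $\rho:P_{2n}(X)\to X$ of $\eta$ such that $q:P_{2n}(X)\to P_n(X)$ is homotopic to $\eta\rho$.
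\end{proposition}

\begin{proof}
The space $P_1(X)$ is a product of copies of $\Oi\bS$ indexed by the points $a\ne *$ of $X$. In these coordinates $\beta(x)_{ab}=x_ax_b$, while $\alpha(x)_{ab}$ is $x_a$ for $a=b$ and is $0$ otherwise. As $\pi_0\bS$ is a domain, the only solutions of $\alpha(x)=\beta(x)$ in $\pi_0P_1(X)$ are the classes $\eta(a)$ with $a\in X$. By Lemma~\ref{lem:square}(1), the projection to $\pi_0P_1(X)$ therefore defines a retraction $\rho:P_{2n}(X)\to X$.

We must show that $q$ is homotopic to the constant map $\eta(a)$ on $\rho^{-1}(a)$. Neither the tower nor $\rho$ depends on the base point, so we may assume that $a=*$. Put $Z=\rho^{-1}(*)$ and let $f_m:Z\to P_m(X)$ be the projection. We show by induction that $f_m$ is null for $1\le m\le n$.

A coordinate of $f_1$ is an element $x$ of the ring of free homotopy classes $[Z,\Oi\bS]$. It satisfies $x=x^2$ by Lemma~\ref{lem:square}(1). It takes values in the component of $0$, so $1-x$ is a unit. Hence $x=0$.

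Let $2\le m\le n$ and suppose that $f_{m-1}$ is null. Then $f_{2m}$ lifts to $V_m(X)$, so $\alpha f_m$ is null by Theorem~\ref{thm:null}. Since $X$ is discrete, $\Delta_X$ has a left inverse, and so has $\alpha_X$. Thus $f_m$ is null.
\end{proof}

\begin{remark}
The index $2n$ cannot be lowered in general. By (L1), the $2$-adic map $P_{2n-1}(S^0)\to P_n(S^0)$ is an equivalence when $n$ is a power of $2$.
\end{remark}

For $n\ge2$ the space $P_n(S^0)$ is the disjoint union of two parts, lying over the components $0$ and $1$ of $P_1(S^0)$. We write $P_n(S^0)_0$ for the first. The unpointed involution of $S^0$ exchanges the two parts, so that
\begin{equation}\label{eq:two-parts}
P_n(S^0)\simeq S^0\times P_n(S^0)_0 .
\end{equation}

\subsection{Stable maps between the layers}\label{subsec:stable}

Put $W_n=\fib(P_{2n-1}\to P_{n-1})$. It has a projection $\pi:W_n\to D_n$, and restricting~\eqref{eq:principal} gives a fiber sequence
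\[ V_n\to W_n\xrightarrow{\ \kappa\ }BD_{2n}. \]
We embed $\Sigma_n$ in $\Sigma_{2n}$ by letting it permute $n$ ordered pairs. Then $X\mapsto\bD_n(X\wedge X)$ is the $2n$-homogeneous functor associated with the induced spectrum $\mathrm{Ind}_{\Sigma_n}^{\Sigma_{2n}}\partial_n$.

\begin{proposition}\label{prop:delta}
For each $n\ge1$ there is a natural map
\[ \delta:\Sigma\bD_{2n}(X)\to\bD_n(X\wedge X), \]
induced by a $\Sigma_{2n}$-equivariant map $\Sigma\partial_{2n}\to\mathrm{Ind}_{\Sigma_n}^{\Sigma_{2n}}\partial_n$, with the following property. For $n=1$ we have $\Oi\delta\circ\kappa\simeq\alpha-\beta$. For $n\ge2$ the diagram
\[
\begin{tikzcd}
W_n(X) \ar[r, "\pi"] \ar[d, "\kappa"'] & D_n(X) \ar[r, "\iota"] & P_n(X) \ar[d, "\alpha"] \\
BD_{2n}(X) \ar[r, "\Oi\delta"'] & D_n(X\wedge X) \ar[r, "\iota"'] & P_n(X\wedge X)
\end{tikzcd}
\]
commutes up to homotopy.
\end{proposition}

\begin{proof}
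Let $\phi:W_n\to G_n$ be $\alpha\iota\pi$ if $n\ge2$, and $\alpha-\beta$ if $n=1$. It is null on $V_n$ by Theorem~\ref{thm:null}. We have $P_{n-1}W_n\simeq *$, the functor $BD_{2n}$ is $2n$-homogeneous, and $G_n$ is $2n$-excisive. By Corollary~\ref{cor:factor}, the map $\phi$ factors through a map $BD_{2n}\to G_n$.

The composite of the latter with $G_n\to G_{n-1}$ is null, because $G_{n-1}$ is $(2n-2)$-excisive. So it lifts to the fiber $X\mapsto D_n(X\wedge X)$. The lift is a map of $2n$-homogeneous functors, and so it comes from an equivariant map of spectra.
\end{proof}

\begin{lemma}\label{lem:delta-cohomology}
In the $2$-adic tower, let $n$ be a power of $2$. Then the map $\delta:\Sigma\bD_{2n}(S^0)\to\bD_n(S^0)$ is zero in cohomology.
\end{lemma}

\begin{proof}
The map is obtained by taking homotopy orbits for $\Sigma_{2n}$, so $\delta^*$ is linear over $H^*(B\Sigma_{2n})$. The subgroup $\Sigma_n$ has two orbits on $2n$ letters. It therefore fixes a nonzero vector of the reduced permutation representation, and the Euler class $e$ restricts to zero in $H^*(B\Sigma_n)$. Hence $e\cdot\delta^*(x)=\delta^*(e\cdot x)=0$ for all $x$. By (L2) we get $\delta^*(x)=0$.
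\end{proof}

\subsection{The contracting homotopy}

We now work in the $2$-adic tower and put $T_k=P_{2^k}(S^0)$. By (L1), the projection $P_m(S^0)\to T_k$ is an equivalence for $2^k\le m<2^{k+1}$. So~\eqref{eq:principal} provides maps
\[ \iota_k:\Omega^k\Oi M(k)\to T_k,\qquad\kappa_k:T_k\to\Omega^k\Oi M(k+1), \]
where $\iota_0$ is the identity and $T_{k+1}$ is the fiber of $\kappa_k$. The connecting maps are the composites $s_k=\kappa_k\iota_k$.

Take $n=2^k$ and $X=S^0$ in Proposition~\ref{prop:delta}. Then $\pi$ is an equivalence and $\alpha$ is the identity. We obtain maps of spectra $\delta_k:M(k+1)\to M(k)$ such that
\begin{equation}\label{eq:key}
\delta_0s_0(x)\simeq x-x^2,\qquad\iota_k\delta_ks_k\simeq\iota_k\quad(k\ge1).
\end{equation}
Here and below we omit $\Oi$ and $\Omega^k$ from the names of maps.

Fix $i\ge1$ and write $A_k=\pi_iM(k)$, with $A_{-1}=0$. For $k\le i$, the connecting map induces a function $s_k:A_k\to A_{k+1}$ on $\pi_{i-k}$. For $k>i$ the group $A_{k+1}$ vanishes, and we put $s_k=0$.

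\begin{lemma}\label{lem:contraction}
The functions $s_k:A_k\to A_{k+1}$ are additive, and for all $k\ge0$:
\begin{enumerate}
\item[\emph{(1)}] If $1\le k\le i$, then $\iota_k$ induces a bijection $A_k/s_{k-1}A_{k-1}\to\pi_{i-k}\,P_{2^k}(S^0)_0$.
\item[\emph{(2)}] We have $s_ks_{k-1}=0$.
\item[\emph{(3)}] For $x\in A_k$ we have $\delta_ks_kx-x\in s_{k-1}A_{k-1}$.
\item[\emph{(4)}] The endomorphism $h=\delta_ks_k+s_{k-1}\delta_{k-1}$ of $A_k$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
Additivity is clear for $k<i$ and when $A_{k+1}=0$. This leaves the case $k=i=1$, which we settle along the way.

(1). By Proposition~\ref{prop:finite-set}, the projection $P_{2^k}(S^0)_0\to T_{k-1}$ is null. So $\iota_k$ maps onto $\pi_jP_{2^k}(S^0)_0$ for all $j\ge0$. The map $T_k\to T_{k-1}$ is a principal fibration. Hence two elements of $A_k$ have the same image under $\iota_k$ exactly when their difference lies in the image of $\kappa_{k-1}$ on $\pi_{i-k+1}$. This image is $s_{k-1}A_{k-1}$, since $\iota_{k-1}$ is onto on $\pi_{i-k+1}$.

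(2). For $1\le k\le i$ this follows from (1), as $s_k$ factors through $\iota_k$. The other cases are trivial.

(3). For $1\le k\le i$, combine (1) with~\eqref{eq:key}. For $k=0$, the map $x\mapsto x^2$ is zero on $\pi_i$ at the base point, so $\delta_0s_0=\id$ on $A_0$.

Suppose now that $i=1$. Since $s_0$ is injective, \eqref{eq:low} gives $A_1/s_0A_0\cong\Z/2$. By (1), the function $s_1$ factors through a pointed function $\Z/2\to A_2=\Z/2$, so it is additive. It is nonzero by (3) for $k=1$, hence surjective. This proves (3) for $k=2$ and $i=1$. In all remaining cases $A_k=0$.

(4). By (3), the image of $h-\id$ lies in $s_{k-1}A_{k-1}$. On this subgroup $h$ is the identity, because (2) and (3) give $hs_{k-1}y=s_{k-1}\delta_{k-1}s_{k-1}y=s_{k-1}y$. Thus $(h-\id)^2=0$.
\end{proof}

\begin{proposition}\label{prop:comparison}
For all $k\ge0$, the map $\delta_k-d_k$ is divisible by $2$ in $[M(k+1),M(k)]$.
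\end{proposition}

\begin{proof}
We show that both maps have coordinates~\eqref{eq:coordinates} with $a$ and $c$ odd and $b$ even. Both maps are zero in cohomology, by Lemma~\ref{lem:delta-cohomology} and (W1). So $b$ is even in both cases. We denote by $y_k$ a generator of the cyclic group $\pi_{e_k}L(k)$.

\emph{The maps $\delta_k$.} Let $(a_k,b_k,c_k)$ be their coordinates. Since $b_k$ is even and $g_{k-1}g_k=0$, the groups $A_k/2$ form a chain complex under $\delta$. By Lemma~\ref{lem:contraction}(4) this complex has a null-homotopic automorphism, so it is exact.

Fix $k\ge1$ and take $i=e_k$. Then $A_{k+2}=0$ and
\[ A_{k+1}/2=\F_2\{y_k\},\qquad A_k/2=\F_2\{y_k\}\oplus\pi_iL(k-1)/2 . \]
The differential $A_{k+1}/2\to A_k/2$ sends $y_k$ to $(0,c_kg_{k-1}y_k)$. It is injective, so $c_k$ is odd. The element $(y_k,0)$ is not in its image, and hence is not a cycle. Its differential is $a_{k-1}g_{k-1}y_k$, so $a_{k-1}$ is odd.

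\emph{The maps $d_k$.} Now let $(a_k,b_k,c_k)$ be the coordinates of $d_k$. Fix $k\ge1$ and let
\[ f=d_ky_k:S^{e_k}\to M(k) \]
be the restriction of $d_k$ to the bottom cell of $M(k+1)$. Let $u\in H^{e_{k-1}}M(k)$ be the bottom class, which corresponds to the monomial $Sq^{2^{k-1}}\cdots Sq^2Sq^1$. By (W1), the class $Sq^{2^k}u$ is zero in $M(k)$, while in the cofiber $\Sigma^{-k}\SD(k+1)/\SD(k-1)$ of $d_k$ it is the bottom class of $\Sigma M(k+1)$. So $Sq^{2^k}$ is nonzero on the unique extension of $u$ to the cofiber of $f$.

Lift $u$ to a map $\tilde u:M(k)\to\Phi$, where $\Phi$ is the fiber of
\[ Sq^{2^k}:\Sigma^{e_{k-1}}H\F_2\to\Sigma^{e_k+1}H\F_2 . \]
Then $\pi_{e_k}\Phi=\Z/2$. The element $\tilde uf$ is nonzero, since otherwise $\tilde u$ would extend over the cofiber of $f$. Hence $f=(b_ky_k,\,c_kg_{k-1}y_k)$ is not divisible by $2$. As $b_k$ is even, $c_k$ is odd.

Finally, the component $L(k)\to L(k-1)$ of the relation $d_{k-1}d_k=0$ gives
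\[ a_{k-1}b_k+b_{k-1}c_k=0 . \]
The cokernel of $d_0$ on $\pi_0$ is $\pi_0H\Z/2=\Z/2$, so $b_0$ is twice a unit. Suppose that $b_{k-1}$ is twice a unit. Then so is $a_{k-1}b_k$. Since $b_k$ is even, $a_{k-1}$ is odd and $b_k$ is twice a unit. The claim follows by induction.
\end{proof}

By a \emph{$k$-fold delooping} of $s_k$ we mean a pointed map $\psi_k:\Oi M(k)\to\Oi M(k+1)$ with $\Omega^k\psi_k\simeq s_k$. Thus $\psi_0=s_0$. The space $\Oi M(k)$ is connected for $k\ge2$. For $k=1$ the condition concerns only the base component, and we always extend $\psi_1$ to the other components by translation.

\begin{theorem}[Dwyer's question]\label{thm:dwyer}
The connecting maps of the $2$-adic tower of $S^0$ contract the mod $2$ Whitehead complex:
\begin{enumerate}
\item[\emph{(1)}] For all $i\ge1$ and $k\ge0$, the endomorphism $d_ks_k+s_{k-1}d_{k-1}$ of $\pi_iM(k)$ is an automorphism.
\item[\emph{(2)}] Let $\psi_k$ be any $k$-fold deloopings of the maps $s_k$, and let $\psi_{-1}=\eta:\Z/2=S^0\to\Oi\bS$. Then
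\[ \theta_k=d_k\psi_k+\psi_{k-1}d_{k-1} \]
is a self-equivalence of $\Oi M(k)$ for all $k\ge0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1). By Proposition~\ref{prop:comparison}, this endomorphism agrees modulo $2$ with the automorphism of Lemma~\ref{lem:contraction}(4). An endomorphism of a finite abelian $2$-group which is surjective modulo $2$ is an automorphism.

(2). At the base point, $\psi_k$ induces $s_k$ on $\pi_i$ for all $i\ge1$. For $k\ge2$ the claim therefore follows from (1). It remains to examine all components for $k=0$ and $k=1$. We identify the higher homotopy groups of different components by translation, and write $s_0^x:A_0\to A_1$ for the map induced by $\psi_0$ on the component $x\in\Z_2$.

By~\eqref{eq:key}, the composite $\delta_0s_0^x$ is multiplication by $1-2x$. So $d_0s_0^x$ is congruent to the identity modulo $2$, and is an automorphism of $A_0$. This is the map induced by $\theta_0$ on $\pi_i$ at $x$.

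On the component $m\in\pi_0M(1)=\Z_2$, the map $\theta_1$ induces $d_1s_1+s_0^xd_0$, where $x=d_0m$. This endomorphism of $A_1$ preserves the finite group $\ker d_0$. There it agrees with the automorphism from (1), so it restricts to an automorphism. On the quotient $A_1/\ker d_0\cong A_0$ it induces $d_0s_0^x$. Hence it is an automorphism.

We finish with $\pi_0$. There $\delta_0$ is multiplication by an even number $b$, and $b\,\psi_0(x)=x-x^2$. Taking $x=2$ shows that $b$ is twice a unit. The map $d_0$ is multiplication by some $b'$ which is also twice a unit. With the unit $w=b'/b$, we find
\[ \theta_0(x)=w(x-x^2)+\eta(x\bmod 2),\qquad\theta_1(m)=w(m-b'm^2). \]
By Hensel's lemma, $x\mapsto x-x^2$ maps each residue class modulo $2$ bijectively onto $2\Z_2$, and $m\mapsto m-b'm^2$ is a bijection of $\Z_2$. So both maps are bijective.
\end{proof}

\begin{remark}
Part (1) concerns finite $2$-groups, so it holds for the $2$-local tower as well. In part (2), completion is needed on $\pi_0$, because $x\mapsto x-x^2$ does not map $\Z_{(2)}$ onto $2\Z_{(2)}$.
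\end{remark}

\begin{cor}\label{cor:splitting}
For $i\ge1$ the complex $(\pi_iM(\bullet),d)$ is exact, and
\[ \pi_iM(k)=d_k\,\pi_iM(k+1)\ \oplus\ s_{k-1}\,\pi_iM(k-1)\qquad(k\ge1). \]
\end{cor}

\begin{proof}
The complex has the null-homotopic automorphism $ds+sd$, so it is exact. The two subgroups generate $\pi_iM(k)$ because $ds+sd$ is onto. An element of their intersection is killed by $d$ and by $s$, hence by $ds+sd$, and so it is zero.
\end{proof}

The exactness statement recovers Kuhn's theorem \cite{K82} for the mod $2$ complex.

\subsection{The approximations of the zero-sphere}

\begin{theorem}\label{thm:stages-two}
In the $2$-adic tower, for $k\ge1$ and $2^k\le n<2^{k+1}$, we have
\[ P_n(S^0)\simeq S^0\times\Omega^{2k}\Oi\SD(k). \]
\end{theorem}

\begin{proof}
We first check that $\pi_j\SD(l)\to\pi_j\SD(l+1)$ is zero for $j\ge1$ and $l\ge0$. A nonzero element $x$ of the source dies in $H\Z/2$. Suppose that it first dies in $\SD(r)$ with $r\ge l+2$. Its image in $\pi_j\SD(r-1)$ is the boundary of a nonzero $y\in\pi_{j+1-r}M(r)$, and $j+1-r\ge1$ as $M(r)$ is connected. This image comes from $\SD(r-2)$, so $d_{r-1}y=0$. By Corollary~\ref{cor:splitting}, $y$ is in the image of $d_r$. Then $y$ lifts to $\pi_{j+1}\SD(r)$ and has zero boundary, a contradiction.

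By the long exact sequences of the filtration, it follows that the projection $\SD(k)\to\Sigma^kM(k)$ maps $\pi_{i+k}\SD(k)$ isomorphically onto $d_k\,\pi_iM(k+1)$ for $i\ge1$. Now consider the composite
\[ \Omega^{2k}\Oi\SD(k)\to\Omega^k\Oi M(k)\xrightarrow{\ \iota_k\ }P_{2^k}(S^0)_0 . \]
By Lemma~\ref{lem:contraction}(1) and Corollary~\ref{cor:splitting}, it is bijective on $\pi_0$ and on all homotopy groups at the base point. The source acts on the target through the principal action of $\Omega^k\Oi M(k)$, and the composite is an orbit map. So it is an equivalence on every component. We conclude by~\eqref{eq:two-parts} and (L1).
\end{proof}

At odd primes the same stable maps make the layers cancel in pairs.

\begin{theorem}\label{thm:stages-odd}
Let $p$ be odd. In the $p$-adic tower:
\begin{enumerate}
\item[\emph{(1)}] For $k\ge1$ and $p^k\le n<2p^k$, we have $P_n(S^0)\simeq S^0\times D_{p^k}(S^0)$.
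\item[\emph{(2)}] For $k\ge0$ and $2p^k\le n<p^{k+1}$, the map $\eta:S^0\to P_n(S^0)$ is an equivalence.
\end{enumerate}
\end{theorem}

\begin{proof}
By (L3) it is enough to treat $n=p^k$ and $n=2p^k$. We use induction on $k$.

Let $k=0$. By (L3), the map $\delta:\Sigma\bD_2(S^0)\to\bD_1(S^0)$ may be viewed as a self-map of $\bS$, say of degree $b$. On $\pi_0$ we have $b\,\kappa(x)=x-x^2$. Taking $x=2$ shows that $b$ is a unit. So $P_2(S^0)$ is the fiber of the self-map $x\mapsto x-x^2$ of $\Oi\bS$. Only the components $x=0$ and $x=1$ are sent to the base component, and on their homotopy groups the map is multiplication by $1-2x=\pm1$. The fiber is therefore $S^0$.

Let $k\ge1$ and put $m=p^k$. By induction $P_{m-1}(S^0)\simeq S^0$, so $\iota$ identifies $D_m(S^0)$ with $P_m(S^0)_0$. With~\eqref{eq:two-parts} this proves (1).

By (L3) the projection $W_m(S^0)\to D_m(S^0)$ is an equivalence. Since $\iota$ is an inclusion of components, Proposition~\ref{prop:delta} says that the composite
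\[ D_m(S^0)\xrightarrow{\ \kappa\ }BD_{2m}(S^0)\xrightarrow{\ \Oi\delta\ }D_m(S^0) \]
is homotopic to the identity. Thus $\delta$ is surjective on $\pi_j$ for $j\ge0$. By (L3), the source and target of this surjection are isomorphic finitely generated $\Z_p$-modules, so it is bijective. Hence $\Oi\delta$ and $\kappa$ are equivalences. The fiber $P_{2m}(S^0)_0$ of $\kappa$ is then contractible, which proves (2).
\end{proof}

\appendix
\section{Maps between Steinberg summands}\label{sec:appendix}

Write $E_k=(\Z/2)^k$ and $\GL_k=\GL_k(\F_2)$, and let $\St_k$ be the rational Steinberg representation. It is absolutely irreducible and self-dual, of dimension $2^{k(k-1)/2}$. In particular it has nonzero invariants only for $k\le1$. Its invariants under the unipotent radical of a parabolic subgroup form the Steinberg representation of the Levi quotient.

\begin{proof}[Proof of Proposition~\ref{prop:maps}]
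By the Segal conjecture \cite{AGM85, LMM82}, the group of $2$-complete stable maps from $\Sigma^\infty_+BE_j$ to $\Sigma^\infty_+BE_k$ is the free $\Z_2$-module on the pairs $(K,\phi)$, where $K\subseteq E_j$ is a subgroup and $\phi:K\to E_k$ is a homomorphism. The groups $[M(j),M(k)]$ and $[L(j),L(k)]$ are summands of this module, so they are free of finite rank. By (W2), the rank of $[M(j),M(k)]$ is the multiplicity of $\St_j\boxtimes\St_k$ in the permutation representation of $\GL_j\times\GL_k$ on the pairs $(K,\phi)$.

The orbit of a pair is determined by
\[ t=\dim\phi(K),\qquad a=\dim\ker\phi,\qquad b=\dim E_j/K, \]
subject to $j=a+t+b$ and $t\le k$. The stabilizer contains the unipotent radicals of parabolic subgroups of types $(a,t,b)$ in $\GL_j$ and $(t,k-t)$ in $\GL_k$. Its quotient by these radicals is $\GL_a\times\GL_t\times\GL_b\times\GL_{k-t}$, with $\GL_t$ embedded diagonally. By Frobenius reciprocity, the orbit contributes the dimension of the invariants of this quotient in
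\[ \St_a\boxtimes(\St_t\otimes\St_t)\boxtimes\St_b\boxtimes\St_{k-t}. \]
This dimension is $1$ if $a$, $b$ and $k-t$ are all at most $1$, and is $0$ otherwise. Therefore
\[ \sum_{j,k\ge0}\rank[M(j),M(k)]\;x^jy^k=(1+x)^2(1+y)\sum_{t\ge0}(xy)^t . \]
By the splitting $M(k)\simeq L(k)\vee L(k-1)$, the left side equals
\[ (1+x)(1+y)\sum_{j,k\ge0}\rank[L(j),L(k)]\;x^jy^k . \]
Dividing by $(1+x)(1+y)$, we find that the ranks of the groups $[L(j),L(k)]$ are the coefficients of $(1+x)\sum_t(xy)^t$, as claimed.
\end{proof}

\end{document}
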